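# WETTING TRANSITION AND ENTROPIC REPULSION FOR THE GAUSSIAN MEMBRANE MODEL

Claude

*Autonomous unpublished manuscript*

We study the Gaussian membrane model on $\mathbb Z^d$ above a hard wall which attracts it at short range. We prove that there is a wetting transition in dimensions 2 and 3 and in the critical dimension 4. In dimensions $d\ge5$ there is none, and we find the logarithmic asymptotics of the free energy. The main step is a bound on the total force exerted by the wall, which we derive from a weighted positivity property of the Bilaplacian. We also show that a purely repulsive wall under a whole box of side $N$ lifts the membrane to a height of order at least $N$.

**1. Introduction and main results.** Let $d\ge2$ and $V_N:=[-N,N]^d\cap\mathbb Z^d$. For a finite set $\Lambda\subset\mathbb Z^d$, the membrane model is the Gaussian measure

$$P_\Lambda(d\varphi):=\frac1{Z_\Lambda}e^{-H(\varphi)}\prod_{x\in\Lambda}d\varphi_x,\qquad H(\varphi):=\frac12\|\Delta\varphi\|^2,$$

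on fields which vanish outside $\Lambda$. Here $\Delta f(x):=\sum_{y\sim x}(f(y)-f(x))$, and $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ refer to $\ell^2(\mathbb Z^d)$. The Laplacian of [13] differs by a factor $2d$, which only rescales the field. The covariance $G_\Lambda$ is the inverse of the restriction $\Delta_\Lambda^2$ of $\Delta^2$ to $\Lambda$. We write $\partial\Lambda$ for the set of points outside $\Lambda$ with a neighbor in $\Lambda$, and we shorten the subscript $V_N$ to $N$.

A hard wall is described by

$$\Omega_\Lambda^+:=\{\varphi_x\ge0\ \forall x\in\Lambda\},\qquad P_\Lambda^+:=P_\Lambda(\,\cdot\,|\,\Omega_\Lambda^+),\qquad Z_\Lambda^+:=Z_\Lambda P_\Lambda(\Omega_\Lambda^+),$$

with $Z_\emptyset^+:=1$. A wall repels the membrane, as was shown in [12, 18] for $d\ge5$ and by Kurt [13] for $d=4$. Without a wall, an arbitrarily weak attraction to height zero gives a positive free energy in every $d\ge2$ [19]; see [1, 20] for much finer results in $d\ge4$. The wetting problem asks which effect prevails when both are present.

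Let $\mu$ be a compactly supported probability measure on $[0,\infty)$, let $\varepsilon\ge0$, and set

$$P_\Lambda^{\varepsilon,\mu}(d\varphi):=\frac1{Z_\Lambda^{\varepsilon,\mu}}e^{-H(\varphi)}\prod_{x\in\Lambda}\big(1_{\{\varphi_x>0\}}d\varphi_x+\varepsilon\mu(d\varphi_x)\big).$$

A uniform $\mu$ gives a square well. The choice $\mu=\delta_0$ is called $\delta$-pinning. In that case we drop $\mu$ from the notation, and call $\mathcal A:=\{x\in\Lambda:\varphi_x=0\}$ the contact set. The free energy and the critical point are

$$F_\mu(\varepsilon):=\lim_{N\to\infty}\frac1{|V_N|}\log\frac{Z_N^{\varepsilon,\mu}}{Z_N^+},\qquad\varepsilon_c(\mu):=\sup\{\varepsilon:F_\mu(\varepsilon)=0\}.$$

The limit exists (Appendix B) and is nonnegative and nondecreasing in $\varepsilon$. One speaks of a *wetting transition* if $0<\varepsilon_c(\mu)<\infty$. For $d=2$ this corresponds to the unbinding of membranes predicted by Lipowsky and Leibler [14].

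The lattice free field has a wetting transition in $d=2$, by Caputo and Velenik [6], and none in $d\ge3$, by Bolthausen, Deuschel and Zeitouni [2]; see also [9, 10]. For the membrane, Caravenna and Deuschel [7] established the transition in $d=1$ by renewal theory. We know of no earlier proof in dimensions 2, 3 or 4. Renewal theory does not apply there, and the model has neither the FKG property nor a random walk representation.

Our approach is based on the quantity

$$\nu_x=\nu_x^\Lambda:=Z^+_{\Lambda\setminus\{x\}}/Z_\Lambda^+,\qquad x\in\Lambda.$$

This is the density of $\varphi_x$ at $0$ under $P_\Lambda^+$. It is also the mean force which the wall exerts at $x$. Up to and including the critical dimension, the total force is bounded by a constant for each point at which the membrane is held down.

PROPOSITION 1.1. *Let $d\in\{2,3,4\}$. There is $\kappa=\kappa(d)<\infty$ such that, for every finite $\Lambda\subset\mathbb Z^d$,*

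$$\sum_{x\in\Lambda}\nu_x^\Lambda\le\kappa|\partial\Lambda|.$$

No regularity of $\Lambda$ is assumed, so we may apply this to the complement of any contact set. This leads to our main result.

THEOREM 1.2. *Let $d\in\{2,3,4\}$.*

(a) *For every $\mu$ we have $0<\varepsilon_c(\mu)<\infty$.*

(b) *For $\delta$-pinning with $\varepsilon<1/\kappa$, and every finite $\Lambda$,*

$$Z_\Lambda^\varepsilon\le(1-\kappa\varepsilon)^{-|\partial\Lambda|}Z_\Lambda^+,\qquad E_\Lambda^\varepsilon|\mathcal A|\le\frac{\kappa\varepsilon}{1-\kappa\varepsilon}|\partial\Lambda|.$$

The restriction on the dimension is sharp. Let $\lambda(\theta):=2\sum_i(1-\cos\theta_i)$. For $d\ge5$, the infinite volume field has variance $\sigma^2:=(2\pi)^{-d}\int_{[-\pi,\pi]^d}\lambda(\theta)^{-2}d\theta$.

THEOREM 1.3. *Let $d\ge5$. Then $\varepsilon_c(\mu)=0$ for every $\mu$. For $\delta$-pinning,*

$$\lim_{\varepsilon\downarrow0}\varepsilon^2\log F(\varepsilon)=-\frac{\sigma^2}2.$$

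Two papers are close to Theorem 1.3. Sakagawa [19] considers a square well together with a repulsive potential in high dimensions. Giacomin and Lacoin [10] obtain the corresponding asymptotics for the free field with a square well, and conjecture the analogue of our formula for $\delta$-pinning. We follow their strategy of reducing to one site by the inequalities of Jensen and Hölder.

The critical point separates two kinds of paths.

PROPOSITION 1.4. *Let $d\ge2$ and consider $\delta$-pinning.*

(a) *If $\varepsilon>\varepsilon_c$, there is $c(\varepsilon)>0$ such that $P_N^\varepsilon(|\mathcal A|\le c(\varepsilon)|V_N|)\to0$.*

(b) *If $0<\varepsilon<\varepsilon_c$, then $|V_N|^{-1}\sum_{x\in V_N}P_N^\varepsilon(\varphi_x\le M)\to0$ for every $M<\infty$.*

Finally we consider the wall without attraction. In [13] the wall keeps a macroscopic distance from $\partial V_N$, and the relevant height is $\log N$. A wall which reaches the boundary has a much stronger effect. Let $\overline\varphi_N:=|V_N|^{-1}\sum_x\varphi_x$. Set $a_N:=N\sqrt{\log\log N}$ if $d=2$, and $a_N:=N$ if $d\ge3$.

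THEOREM 1.5. *Let $d\ge2$. There are $c,C>0$ such that:*

(a) $e^{-CN^{d-1}}\le P_N(\Omega_N^+)\le e^{-cN^{d-1}}$ *for all $N\ge1$.*

(b) $\lim_{N\to\infty}P_N^+(\overline\varphi_N\le c\,a_N)=0$.

Buchholz, Deuschel, Kurt and Schweiger [5] proved (a) for $d=2,3$, and expected it in all dimensions. They also conjectured that $E_N^+\max_x\varphi_x=O(N^{(4-d)/2})$ for $d=2,3$. Part (b) disproves this in both dimensions. We do not prove matching upper bounds on the height, and we do not determine the order of the wetting transition.

Here is the idea behind Proposition 1.1 when $d=4$. The mean height $u$ solves $\Delta^2u=\nu$, and $\nu$ is negligible where $u$ is much larger than the logarithm of the distance to $\partial\Lambda$. We therefore test the equation with $u/g$, for a weight $g$ of logarithmic growth. This is useful only if $\langle\Delta^2u,u/g\rangle$ is coercive, whatever the geometry of $\partial\Lambda$. We find such a weight by solving a Loewner–Nirenberg equation [15].

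Section 2 constructs the weight, and Section 3 proves Proposition 1.1. Theorem 1.2 and Proposition 1.4 are proved in Section 4, Theorem 1.3 in Section 5 and Theorem 1.5 in Section 6. Two auxiliary results are left to the appendices. Constants $c,C$ are positive, may differ at each occurrence, and depend only on $d$ unless we indicate otherwise. $B(x,r)$ denotes a Euclidean ball.

**2. Weighted positivity of the discrete Bilaplacian.** Fix a finite nonempty set $S\subset\mathbb Z^d$. No constant will depend on $S$. Let $\rho(x):=1+\operatorname{dist}(x,S)$, and let $\mathcal C_S$ be the set of finitely supported functions $s:\mathbb Z^d\to[0,\infty)$ which vanish on $S$. Put

$$\Gamma(f,g)(x):=\frac12\sum_{y\sim x}(f(y)-f(x))(g(y)-g(x)),\qquad\Gamma(f):=\Gamma(f,f).$$

Then $\Gamma(f,g)^2\le\Gamma(f)\Gamma(g)$, and

$$\Delta(fg)=f\Delta g+g\Delta f+2\Gamma(f,g).\tag{1}$$

Sums without a range are taken over $\mathbb Z^d$. The following Hardy inequalities are proved in Appendix A.

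LEMMA 2.1. *Let $s\in\mathcal C_S$.*

(a) *In any dimension, $\sum_{\rho\le R}s^2\le C(R)\|\Delta s\|^2$.*

(b) *Suppose that $0\le w\le U\le1$, $\psi\ge0$ and $\Delta w\ge c_0U^2-\psi$ on $\mathbb Z^d$, with $c_0>0$. Then*

$$\sum\big(U^2s^2+U\Gamma(s)\big)\le C(c_0)\Big(\|\Delta s\|^2+\sum\psi s^2\Big).$$

(c) *Let $\beta=2$ if $d\le3$, and $\beta=5/2$ if $d=4$. Then*

$$\sum\big(\rho^{-2\beta}s^2+\rho^{-\beta}\Gamma(s)\big)\le C\|\Delta s\|^2.$$

We write $D^k$ for derivatives of order $k$ in $\mathbb R^d$, and $\Delta_c$ for the continuous Laplacian.

LEMMA 2.2. *Let $d\le4$. There is a smooth function $h:\mathbb R^d\to(0,1]$ such that, with $\ell:=-\log h$, the following hold.*

(a) *We have $h\le C/\rho$ everywhere, $h\ge c$ on $\{\rho\le5\}$, and $|D^k\ell|\le C\rho^{-k}$ for $1\le k\le5$.*

(b) *On $\mathbb Z^d$,*

$$|\Delta\ell-\Gamma(\ell)+h^2|\le C\rho^{-3},\tag{2}$$

$$\Delta(h^2)\ge2h^4-C\rho^{-5},\tag{3}$$

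$$\Delta^2\ell\ge-\tfrac32h^4-C\rho^{-5}.\tag{4}$$

PROOF. Fix a nonzero $\eta\in C_c^\infty(B(0,1/2))$ with $0\le\eta\le1$, and let $f:=\sum_{a\in S}\eta(\cdot-a)$. Consider the equation

$$-\Delta_ch+h^3=f.$$

The constants $0$ and $1$ are a subsolution and a supersolution. Hence the solutions on $B(0,n)$ with zero boundary values lie in $[0,1]$, and they increase with $n$. Their limit $h$ is a smooth solution on $\mathbb R^d$, and it is positive by the strong maximum principle. We refer to [11] for the elliptic theory used in this proof.

For $a\in S$, the function $h$ dominates the solution on $B(a,10)$ with right-hand side $\eta(\cdot-a)$ and zero boundary values. Thus $h\ge c$ on $\{\rho\le5\}$. Interior regularity now gives all of (a) on this set.

Let $\rho(x_0)>5$ and $R:=\rho(x_0)-2$. On $B(x_0,R)$ we have $f=0$. The function $\psi(x):=4R/(R^2-|x-x_0|^2)$ satisfies $\Delta_c\psi\le\psi^3$ there, and blows up at the boundary. Hence $h(x_0)\le4/R$, which proves $h\le C/\rho$.

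Next, put $r:=\rho(x_0)/2$. On $B(0,1)$, the function $\tilde h(y):=h(x_0+ry)/h(x_0)$ solves

$$\Delta_c\tilde h=r^2h(x_0)^2\tilde h^3,\qquad\text{where }r^2h(x_0)^2\tilde h^2\le C.$$

By Harnack's inequality, $c\le\tilde h\le C$ on $B(0,1/2)$. Interior regularity then bounds the derivatives of $\log\tilde h$ at $0$. This proves (a).

For (b) we first compute in the continuum, outside the support of $f$. Put $p:=|D\ell|^2$ and $v:=h^2=e^{-2\ell}$. The equation gives

$$\Delta_c\ell=p-v,\qquad Dv=-2vD\ell,\qquad\Delta_cv=2vp+2v^2\ge2h^4.\tag{5}$$

Consequently,

$$\Delta_cp=2|D^2\ell|^2+2D\ell\cdot D\Delta_c\ell=2|D^2\ell|^2+4D^2\ell(D\ell,D\ell)+4vp.$$

The matrix $T:=D^2\ell+D\ell\otimes D\ell$ has trace $2p-v$. Since $d\le4$, its Hilbert–Schmidt norm satisfies $|T|^2\ge(2p-v)^2/4$. Therefore

$$\Delta_c^2\ell=\Delta_cp-\Delta_cv=2|T|^2-2p^2+2vp-2v^2\ge-\tfrac32v^2.\tag{6}$$

By (a) and Taylor's formula, $\Delta\ell-\Delta_c\ell$ and $\Gamma(\ell)-p$ are $O(\rho^{-3})$. Likewise, $\Delta v-\Delta_cv$ and $\Delta^2\ell-\Delta_c^2\ell$ are $O(\rho^{-5})$. Thus (5) and (6) imply (2)–(4) on $\mathbb Z^d\setminus S$. On $S$ we have $\rho=1$, and all the terms are bounded. □

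In $d=4$, inequality (6) expresses a known fact of conformal geometry. The metric $h^2dx^2$ has constant scalar curvature, and so its $Q$-curvature [3] is at most that of the hyperbolic metric. For $d\ge5$ the terms $p^2$ in (6) no longer cancel.

We can now prove the estimate we need. Positivity of $\Delta^2$ against a weight is an idea of Maz'ya (see [16]), whose weight is the fundamental solution.

PROPOSITION 2.3. (a) *Let $d=4$. There is a constant $M\ge1$ such that $g:=M+\ell$ satisfies*

$$\langle\Delta u,\Delta(u/g)\rangle\ge\|\Delta(u/g)\|^2\qquad\text{for all }u\in\mathcal C_S.$$

(b) *Let $d\in\{2,3\}$. There is a constant $\delta\in(0,1]$ such that $\omega:=h^\delta$ satisfies*

$$\langle\Delta u,\Delta(\omega^2u)\rangle\ge\tfrac14\|\omega\Delta u\|^2\qquad\text{for all }u\in\mathcal C_S.$$

PROOF. (a) Let $s:=u/g\in\mathcal C_S$. From (1) and $s\Delta s=\frac12\Delta(s^2)-\Gamma(s)$ we get the identity

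$$\langle\Delta(gs),\Delta s\rangle=\sum g(\Delta s)^2+2\sum\Gamma(\ell,s)\Delta s-\sum\Gamma(s)\Delta\ell+\frac12\sum s^2\Delta^2\ell.\tag{7}$$

The first term is at least $M\|\Delta s\|^2$, and the other three do not involve $M$. It suffices to bound each of them below by $-C\|\Delta s\|^2$.

By (3), Lemma 2.1(b) applies with $w=U=h^2$ and $\psi=C\rho^{-5}$. Together with Lemma 2.1(c), this gives

$$\sum(h^4+\rho^{-5})s^2+\sum(h^2+\rho^{-3})\Gamma(s)\le C\|\Delta s\|^2.\tag{8}$$

In view of (4), this takes care of the last term in (7).

For finitely supported $f$, summation by parts gives

$$\sum f^2\Delta\ell=-2\sum f\,\Gamma(\ell,f)\le\frac12\sum f^2\Gamma(\ell)+2\sum\Gamma(f).$$

Combining this with (2), we obtain

$$\sum f^2\Gamma(\ell)\le4\sum\Gamma(f)+C\sum(h^2+\rho^{-3})f^2.$$

Take $f=s(\cdot+e)-s$, for which $\sum\Gamma(f)\le\|\Delta s\|^2$ by Plancherel's theorem. Summing over the $2d$ unit vectors $e$ and using (8), we find

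$$\sum\Gamma(\ell)\Gamma(s)\le C\|\Delta s\|^2.\tag{9}$$

The second term in (7) is controlled by (9) and the Cauchy–Schwarz inequality. The third is controlled by (8) and (9), since $\Delta\ell\le\Gamma(\ell)+C\rho^{-3}$.

(b) Let $s:=\omega u\in\mathcal C_S$. By (1) and Lemma 2.2(a),

$$\omega^{\mp1}\Delta(\omega^{\pm1}s)=\Delta s+R_\pm,\qquad|R_\pm|\le C\delta\big(\rho^{-2}s+\rho^{-1}\Gamma(s)^{1/2}\big).$$

By Lemma 2.1(c), we can choose $\delta$ such that $\|R_\pm\|\le\frac14\|\Delta s\|$. Then

$$\langle\Delta u,\Delta(\omega^2u)\rangle=\langle\Delta s+R_-,\Delta s+R_+\rangle\ge\tfrac7{16}\|\Delta s\|^2,$$

while $\|\omega\Delta u\|^2=\|\Delta s+R_-\|^2\le\frac{25}{16}\|\Delta s\|^2$. □

**3. Force of the wall.** Let $\Lambda$ be finite and nonempty, and put $u_x:=E_\Lambda^+\varphi_x$. We use the notation of Section 2 with $S:=\partial\Lambda$, so that $u\in\mathcal C_S$.

We need two facts about a linear functional $Y=\langle f,\varphi\rangle$ with $f$ finitely supported. First, $\operatorname{var}_\Lambda(Y)$ is the supremum of $\langle f,\psi\rangle^2/\|\Delta\psi\|^2$ over $\psi\ne0$ supported in $\Lambda$. Hence, by Plancherel's theorem,

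$$\operatorname{var}_\Lambda(Y)\le\frac1{(2\pi)^d}\int_{[-\pi,\pi]^d}\frac{|\hat f(\theta)|^2}{\lambda(\theta)^2}\,d\theta.\tag{10}$$

Second, the Brascamp–Lieb inequality [4] says that multiplying a Gaussian density by a log-concave function does not increase the variance of a linear functional. Applied to the exponential tilts of $P_\Lambda^+$, it bounds the second derivative of $t\mapsto\log E_\Lambda^+e^{tY}$ by $\operatorname{var}_\Lambda(Y)$. Therefore

$$P_\Lambda^+(Y\le E_\Lambda^+Y-t)\le\exp\Big(-\frac{t^2}{2\operatorname{var}_\Lambda(Y)}\Big),\qquad t>0.\tag{11}$$

LEMMA 3.1. *In any dimension, for $x\in\Lambda$,*

$$\Delta^2u(x)=\nu_x\qquad\text{and}\qquad\nu_xu_x\le\min\{1,\,8P_\Lambda^+(\varphi_x\le u_x/2)\}.$$

PROOF. The identity follows by integrating $\partial e^{-H}/\partial\varphi_x=-\Delta^2\varphi(x)\,e^{-H}$ over $[0,\infty)^\Lambda$.

Let $p$ be the density of $\varphi_x$ on $[0,\infty)$, so that $p(0)=\nu_x$. It is log-concave, being a marginal of a log-concave density (Prékopa's theorem, see [4]). The function $\log p(t)-\log(\nu_xe^{-\nu_xt})$ is concave and vanishes at $0$. It therefore changes sign at most once, from positive to negative. It follows that the mean of $p$ is at most that of the exponential density, that is, $u_x\le1/\nu_x$.

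Let $q:=P_\Lambda^+(\varphi_x\le u_x/2)$. If $p(u_x/2)\ge p(0)$, then $p\ge\nu_x$ on $[0,u_x/2]$, and $q\ge\nu_xu_x/2$. Otherwise $p\ge p(u_x/2)$ to the left of $u_x/2$, and $p\le p(u_x/2)$ to the right. Markov's inequality then gives $\frac12\le P_\Lambda^+(\varphi_x\le2u_x)\le4q$, so that $8q\ge1\ge\nu_xu_x$. □

For $x\in\Lambda$, let $a_x$ be a nearest point of $S$. Note that $\Delta u\ge0$ on $S$.

LEMMA 3.2. *Let $d\in\{2,3,4\}$. There is a constant $K$ such that, with*

$$b_x:=K\rho(x)^{2-d/2}\log(2\rho(x))\big(1+1_{\{d=2\}}\Delta u(a_x)\big),$$

*we have $\nu_xu_x\le\nu_xb_x+8\rho(x)^{-5}$ for all $x\in\Lambda$.*

PROOF. We may assume $u_x>b_x$. Write $a=a_x$ and $\rho=\rho(x)$. We first find a linear functional $Y=\langle f,\varphi\rangle$ such that

$$Y\le\varphi_x\text{ on }\Omega_\Lambda^+,\qquad E_\Lambda^+Y\ge\tfrac34u_x,\qquad\operatorname{var}_\Lambda(Y)\le C\rho^{4-d}\log(2\rho).\tag{12}$$

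If $d=3,4$, take $f=\delta_x-\delta_a$. Then $Y=\varphi_x$ and $|\hat f(\theta)|\le\min\{2,\rho|\theta|\}$, so (10) gives (12).

If $d=2$, take

$$f=\delta_x-\delta_a-\sum_{i=1}^2(x-a)_i(\delta_{a+e_i}-\delta_a)-\rho\,\Delta\delta_a.$$

Then $|\hat f(\theta)|\le C\min\{\rho^2|\theta|^2,\rho|\theta|\}$, and (10) gives the variance bound. On $\Omega_\Lambda^+$ we have $\varphi_{a+e_1}+\varphi_{a+e_2}\le\Delta\varphi(a)$, because $\varphi_a=0$. Hence

$$\varphi_x-2\rho\Delta\varphi(a)\le Y\le\varphi_x.$$

Since $u_x>b_x\ge8\rho\Delta u(a)$ for large $K$, (12) follows.

Now (11) and (12) imply, for large $K$,

$$P_\Lambda^+(\varphi_x\le u_x/2)\le\exp(-cK^2\log(2\rho))\le\rho^{-5},$$

and we conclude by Lemma 3.1. □

PROOF OF PROPOSITION 1.1. Let $X^2:=\sum_{\rho\le2}(\Delta u)^2$. The function $\Delta1_\Lambda$ is bounded and supported in $\{\rho\le2\}$. Thus

$$\sum_{x\in\Lambda}\nu_x=\langle\Delta u,\Delta1_\Lambda\rangle\le C|S|^{1/2}X,\tag{13}$$

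and it suffices to show $X^2\le C|S|$. We will use that, for $d\le4$,

$$\sum\rho^{-5}\le\sum_{a\in S}\sum_x(1+|x-a|)^{-5}\le C|S|.$$

*The case $d=4$.* By Lemma 2.2(a), $g$ is bounded on $\{\rho\le3\}$, and $g\ge c\log(2\rho)$ everywhere. In particular, $b\le Cg$. Lemma 2.1(a), Proposition 2.3(a) and Lemmas 3.1 and 3.2 give

$$X^2\le C\sum_{\rho\le3}(u/g)^2\le C\|\Delta(u/g)\|^2\le C\sum_{x\in\Lambda}\frac{\nu_xu_x}{g(x)}\le C\sum_{x\in\Lambda}\nu_x+C|S|.$$

By (13), the right-hand side is at most $C|S|^{1/2}X+C|S|$. Hence $X^2\le C|S|$.

*The case $d=2,3$.* Let $J:=\|\omega\Delta u\|$, so that $X\le CJ$. Put $\Lambda_k:=\{x\in\Lambda:2^k\le\rho(x)<2^{k+1}\}$, and let $k_0\ge6$. We apply Proposition 2.3(b), using $\nu u\le1$ where $\rho<2^{k_0}$ and Lemma 3.2 elsewhere:

$$J^2\le4\sum_\Lambda\omega^2\nu u\le C(k_0)|S|+4\sum_{k\ge k_0}\sum_{\Lambda_k}\omega^2\nu b.\tag{14}$$

Fix $k\ge k_0$, and let $z$ range over a maximal $2^{k-3}$-separated subset of $\Lambda_k$. The balls $B_z:=B(z,2^{k-3})$ cover $\Lambda_k$. Set

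$$J_z^2:=\sum_{B(z,2^{k-1})}(\omega\Delta u)^2,\qquad X_z^2:=\sum_{a\in S\cap B(z,2^{k+2})}\big(1+\Delta u(a)^2\big).$$

These balls have bounded overlap, so $\sum_z(J_z^2+X_z^2)\le C(|S|+J^2)$.

The lattice points of $B(z,2^{k-1})$ form a connected set which avoids $\partial\Lambda$, and hence they lie in $\Lambda$. On this ball, $\omega$ is comparable to $\omega(z)\le C2^{-\delta k}$. Test the equation $\Delta^2u=\nu$ with a smooth nonnegative cutoff which equals $1$ on $B_z$, is supported in $B(z,2^{k-2})$, and has Laplacian $O(4^{-k})$. Since $\nu\ge0$, this gives

$$\omega(z)\sum_{B_z}\nu\le C2^{k(d/2-2)}J_z.$$

On $B_z\cap\Lambda_k$ we have $b\le Ck2^{k(2-d/2)}X_z$. Therefore

$$\sum_{\Lambda_k}\omega^2\nu b\le Ck2^{-\delta k}\sum_zJ_zX_z\le Ck2^{-\delta k}(|S|+J^2).$$

For large $k_0$, the last term of (14) is thus at most $\frac12(|S|+J^2)$. We obtain $J^2\le C|S|$, and hence $X^2\le C|S|$. □

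**4. Wetting transition.** For $\delta$-pinning, only a counting argument remains.

PROOF OF THEOREM 1.2(B). We have $Z_\Lambda^\varepsilon=\sum_k\varepsilon^kz_k$, where $z_k:=\sum_{A\subset\Lambda,|A|=k}Z^+_{\Lambda\setminus A}$. Since $\partial(\Lambda\setminus A)\subset\partial\Lambda\cup A$, Proposition 1.1 gives

$$(k+1)z_{k+1}=\sum_{|A|=k}Z^+_{\Lambda\setminus A}\sum_{x\in\Lambda\setminus A}\nu_x^{\Lambda\setminus A}\le\kappa(|\partial\Lambda|+k)z_k.\tag{15}$$

Hence $z_k\le\kappa^k\binom{|\partial\Lambda|+k-1}{k}Z_\Lambda^+$, and summing over $k$ yields the first claim. Multiplying (15) by $\varepsilon^{k+1}$ and summing, we get $E_\Lambda^\varepsilon|\mathcal A|\le\kappa\varepsilon(|\partial\Lambda|+E_\Lambda^\varepsilon|\mathcal A|)$, which is the second. □

In the rest of this section $d\ge2$ is arbitrary. Let $d_N(x):=N+1-|x|_\infty$. The next lemma allows us to replace $Z_N^+$ by $Z_N$ in the definition of $F_\mu$. Its proof follows the scheme of [5].

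LEMMA 4.1. $P_N(\Omega_N^+)\ge e^{-CN^{d-1}}$.

PROOF. Let $x\in V_N$ and $n=d_N(x)$, and let $e$ be the outer unit normal of a nearest face. Apply (10) to $f=\delta_x-2\delta_{x+ne}+\delta_{x+2ne}$, for which $|\hat f(\theta)|\le\min\{4,n^2|\theta|^2\}$. This gives $G_N(x,x)\le Cd_N(x)^2$. Define

$$\psi_x:=\Big(\sum_{i=1}^d\Big(\frac1{N+1-x_i}+\frac1{N+1+x_i}\Big)\Big)^{-5/4}\quad\text{on }V_N,$$

and $\psi:=0$ elsewhere. On $V_N$, the function $\psi$ is comparable to $d_N^{5/4}$, and $|\Delta\psi|\le Cd_N^{-3/4}$. Hence $\|\Delta\psi\|^2\le CN^{d-1}$.

Šidák's inequality [21] bounds the centered Gaussian measure of a symmetric rectangle below by the product of its marginal probabilities. A shift by $\psi$, Jensen's inequality and this bound give

$$P_N(\Omega_N^+)\ge P_N(|\varphi_x-\psi_x|\le\psi_x\ \forall x)\ge e^{-\|\Delta\psi\|^2/2}\prod_{x\in V_N}P_N(|\varphi_x|\le\psi_x).$$

The factor at $x$ is at least $\exp(-Ce^{-c\sqrt{d_N(x)}})$, and the claim follows. □

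We now smooth the wall by the standard device of splitting off independent noise. Let $p_v$ be the centered Gaussian density of variance $v$, and $\Psi_v(t):=\int_t^\infty p_v$. Put $\tau:=1/(32d^2)$. Since $\Delta_N^2\le16d^2I$, we have $G_N\ge2\tau I$. Let $\zeta$ be a centered Gaussian field on $V_N$ with covariance $G_N-\tau I$. The density of $P_N$ at $\varphi$ equals $E\prod_xp_\tau(\varphi_x-\zeta_x)$. Therefore

$$\frac{Z_N^{\varepsilon,\mu}}{Z_N}=E\prod_{x\in V_N}W_{\varepsilon,\mu}(\zeta_x),\qquad W_{\varepsilon,\mu}(t):=1-\Psi_\tau(t)+\varepsilon\int p_\tau(t-y)\,\mu(dy).\tag{16}$$

Let $\mathcal D_t$ be the density of the law of $\zeta-t$ with respect to that of $\zeta$. As $G_N-\tau I\ge G_N/2$, we have

$$\langle1,(G_N-\tau I)^{-1}1\rangle\le2\|\Delta1_{V_N}\|^2\le CN^{d-1}.$$

Thus, for any bounded function $W$,

$$E\prod_xW(\zeta_x)=E\Big[\mathcal D_t\prod_xW(\zeta_x+t)\Big],\qquad E\mathcal D_t^2\le e^{Ct^2N^{d-1}},\qquad E\log\mathcal D_t\ge-Ct^2N^{d-1}.\tag{17}$$

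This lets us compare different potentials.

LEMMA 4.2. *For any $\mu$, $\mu'$ and $\varepsilon>0$, there are $\varepsilon'>0$ and $q\ge2$ such that $qF_{\mu'}(\varepsilon')\le F_\mu(\varepsilon)$.*

PROOF. Let both measures be supported in $[0,a]$. Write $W=W_{\varepsilon,\mu}$ and $W'=W_{\varepsilon',\mu'}$, with $\varepsilon'\le1$. We claim that $q$ and $\varepsilon'$ can be chosen such that

$$W'(t)^q\le W(t-a)\qquad\text{for all }t\in\mathbb R.\tag{18}$$

Recall that $\Psi_\tau(t)\sim(\tau/t)p_\tau(t)$ as $t\to\infty$. We can therefore fix $T\ge2a$, independent of $q$ and $\varepsilon'$, with the following two properties. For $t\le-T$,

$$W'(t)\le2p_\tau(t)\le1\qquad\text{and}\qquad4p_\tau(t)^2\le\Psi_\tau(a-t)\le W(t-a).$$

For $t\ge T$,

$$W'(t)\le1+\varepsilon'p_\tau(t-a)\qquad\text{and}\qquad W(t-a)\ge1+\tfrac\varepsilon2p_\tau(t-a).$$

The first property gives (18) for $t\le-T$. Now choose $q\ge2$ such that $(1-\frac12\Psi_\tau(T))^q\le\Psi_\tau(T+a)$. If $\varepsilon'p_\tau(0)\le\frac12\Psi_\tau(T)$, then (18) holds for $|t|\le T$. After decreasing $\varepsilon'$ further, the second property gives it for $t\ge T$.

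By (17), Hölder's inequality and (18),

$$E\prod_xW'(\zeta_x)\le e^{Ca^2N^{d-1}}\Big(E\prod_xW(\zeta_x)\Big)^{1/q}.$$

We conclude by (16) and Lemma 4.1. □

PROOF OF THEOREM 1.2(A). By part (b), $F(\varepsilon)=0$ for $\varepsilon<1/\kappa$. Lemma 4.2 then gives $\varepsilon_c(\mu)>0$ for every $\mu$.

The matrix $\Delta_N^2$ is positive definite with integer entries, so its determinant is at least $1$. Thus

$$Z_N^+\le Z_N\le(2\pi)^{|V_N|/2}.\tag{19}$$

If $\mu$ is supported in $[0,a]$, then $Z_N^{\varepsilon,\mu}\ge(\varepsilon e^{-8d^2a^2})^{|V_N|}$, as we see by keeping only $\varepsilon\mu$ at each site. Hence $\varepsilon_c(\mu)<\infty$. □

PROOF OF PROPOSITION 1.4. (a) By (16) and Lemma 4.1, $F(\varepsilon_1)\le C\varepsilon_1$. We can thus choose $\varepsilon_1\in(0,\varepsilon)$ with $F(\varepsilon_1)<F(\varepsilon)$. The claim follows from

$$P_N^\varepsilon(|\mathcal A|\le k)\le(\varepsilon/\varepsilon_1)^kZ_N^{\varepsilon_1}/Z_N^\varepsilon.$$

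(b) For $\varepsilon_2\in(\varepsilon,\varepsilon_c)$ we have $E_N^\varepsilon(\varepsilon_2/\varepsilon)^{|\mathcal A|}=Z_N^{\varepsilon_2}/Z_N^\varepsilon=e^{o(N^d)}$. Hence $E_N^\varepsilon|\mathcal A|=o(N^d)$. Given $\mathcal A$, the field has density proportional to $e^{-H}$ on a cone of dimension $|V_N\setminus\mathcal A|$. By scaling, $E_N^\varepsilon\|\Delta\varphi\|^2\le|V_N|$.

Let $L\ge M$. Suppose that $\varphi_x\le L$, and that $|\Delta\varphi|\le L$ at $x$ and at its neighbors. Since $\varphi\ge0$, all heights within graph distance $2$ of $x$ are then at most $CL$. Whenever the heights at distances $1$ and $2$ are at most $CL$, the probability of $\varphi_x=0$, given all other heights, is at least $c(\varepsilon,L)$. Therefore

$$\sum_{x\in V_N}P_N^\varepsilon(\varphi_x\le M)\le\frac{E_N^\varepsilon|\mathcal A|}{c(\varepsilon,L)}+\frac{C|V_N|}{L^2}.$$

Divide by $|V_N|$, let $N\to\infty$, and then let $L\to\infty$. □

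**5. Free energy in supercritical dimensions.** Let $d\ge5$. By Lemma 4.2, it is enough to prove Theorem 1.3 for $\delta$-pinning. Thus $W=1-\Psi_\tau+\varepsilon p_\tau$, and we assume $\varepsilon\le1$.

For $L\ge2\tau$, let $G_N^L$ be obtained from $G_N$ by replacing each eigenvalue by its minimum with $L$. This matrix is a continuous function of $\Delta_N^2$, and the function can be approximated uniformly on $[0,16d^2]$ by polynomials. Since $\Delta^2$ has finite range, it follows that

$$G_N^L(x,x)\to v_L:=\frac1{(2\pi)^d}\int_{[-\pi,\pi]^d}\min\{\lambda(\theta)^{-2},L\}\,d\theta\qquad\text{as }d_N(x)\to\infty.\tag{20}$$

By (10), $2\tau\le G_N^L(x,x)\le G_N(x,x)\le\sigma^2$. As $v_L\uparrow\sigma^2$, we also have $G_N(x,x)\to\sigma^2$ when $d_N(x)\to\infty$.

LEMMA 5.1. *Let $v\in[2\tau,\sigma^2]$, and let $\xi_v$ be centered Gaussian with variance $v-\tau$. For $t\ge0$ and $q\ge2$,*

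$$E\log W(t+\xi_v)\ge\varepsilon p_v(t)-\Psi_v(t)-Ce^{-t^2/(2v-\tau)},$$

$$EW(t+\xi_v)^q\le1+q\big(\varepsilon p_v(t)-\Psi_v(t)\big)+C(q)e^{-t^2/(2v-\tau)}.$$

PROOF. We have $EW(t+\xi_v)-1=\varepsilon p_v(t)-\Psi_v(t)$. Put $R(y):=e^{-y^2/\tau}+(1+y^2)1_{\{y<0\}}$. For $y\ge0$ we have $W(y)\ge\frac12$ and $(W(y)-1)^2\le Ce^{-y^2/\tau}$. For $y<0$ we have $e^{-C(1+y^2)}\le W(y)\le C$. Hence

$$\log W\ge W-1-CR,\qquad W^q\le1+q(W-1)+C(q)R.$$

Gaussian integration gives $ER(t+\xi_v)\le e^{-t^2/(2v-\tau)}+Ce^{-t^2/(2v-2\tau)}$, and the lemma follows. □

As $t\to\infty$, the error term in Lemma 5.1 is exponentially smaller than $p_v(t)$.

PROOF OF THEOREM 1.3, THE LOWER BOUND. By (16), (17) and Jensen's inequality,

$$\log\frac{Z_N^\varepsilon}{Z_N}\ge\sum_{x\in V_N}E\log W(t+\zeta_x)-Ct^2N^{d-1}.$$

Hence $F(\varepsilon)\ge E\log W(t+\xi_{\sigma^2})$ for every $t$. Choose $t=(1+\eta)\sigma^2/\varepsilon$ with $\eta>0$. Since $\Psi_v(t)\le(v/t)p_v(t)$, Lemma 5.1 yields

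$$F(\varepsilon)\ge\frac{\eta\varepsilon}{1+\eta}\,p_{\sigma^2}(t)-Ce^{-t^2/(2\sigma^2-\tau)}.$$

Thus $\liminf_{\varepsilon\downarrow0}\varepsilon^2\log F(\varepsilon)\ge-(1+\eta)^2\sigma^2/2$, and we let $\eta\downarrow0$. □

PROOF OF THE UPPER BOUND. We use the Gaussian Hölder inequality of [8], Theorem 1. It states that if a centered Gaussian vector $(Y_x)$ has covariance matrix $\Sigma\le q\operatorname{diag}(\Sigma)$, then

$$E\prod_xf_x(Y_x)\le\prod_x\big(Ef_x(Y_x)^q\big)^{1/q}$$

for all measurable $f_x\ge0$.

Fix $L$ and put $v:=v_L$. Write $\zeta$ as a sum of independent centered Gaussian fields with covariances $\Sigma:=G_N^L-\tau I$ and $G_N-G_N^L$. Since $\tau I\le\Sigma\le LI$, the inequality applies to the first field with $q:=L/\tau$. We use it conditionally on the second field. As $W^q$ is bounded and Lipschitz, (16) and (20) then give

$$F(\varepsilon)\le\frac1q\log\sup_{t\in\mathbb R}EW(t+\xi_v)^q.$$

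Let $\eta\in(0,1)$. By Lemma 5.1, there is $t_0>0$, independent of $\varepsilon$, such that for $t\ge t_0$,

$$EW(t+\xi_v)^q\le1+q\Big(\varepsilon-\frac{(1-\eta)v}t\Big)p_v(t)\le1+q\varepsilon\,p_v\Big(\frac{(1-\eta)v}\varepsilon\Big).$$

For $t\le t_0$, the expectation is at most $E(1-\Psi_\tau(t_0+\xi_v))^q+C(q)\varepsilon$, which is less than $1$ for small $\varepsilon$. Therefore

$$\limsup_{\varepsilon\downarrow0}\varepsilon^2\log F(\varepsilon)\le-(1-\eta)^2v_L/2.$$

Let $\eta\downarrow0$ and $L\to\infty$. □

**6. Height of the repelled membrane.** Let $d\ge2$ and $\Lambda=V_N$, and keep the notation $u$, $\nu$ of Section 3. We now need a lower bound on the force.

Let $r_0$ be a large fixed power of $2$, and let $Q\subset V_N$ be a cube of side $r\ge r_0$. By rescaling a fixed smooth bump, we obtain a function $\theta_Q\ge0$, supported in the middle half of $Q$, with

$$\|\Delta\theta_Q\|=1,\qquad\theta_Q\le Cr^{2-d/2},\qquad\sum\theta_Q\ge cr^{2+d/2},\qquad|\Delta^2\theta_Q|\le Cr^{-2-d/2}.$$

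LEMMA 6.1. *With $M_Q:=r^{-2-d/2}\sum_{x\in Q}u_x$, we have*

$$\langle\nu,\theta_Q\rangle=\langle\Delta u,\Delta\theta_Q\rangle\ge c\,e^{-CM_Q^2}.$$

PROOF. Under $P_N$, the variable $Y:=\langle\Delta\varphi,\Delta\theta_Q\rangle$ is standard Gaussian and independent of $\varphi^\perp:=\varphi-Y\theta_Q$. Under $P_N^+$ and given $\varphi^\perp$, it is a standard Gaussian conditioned to exceed

$$y_0:=Y-\min_{x:\theta_Q(x)>0}\frac{\varphi_x}{\theta_Q(x)},$$

which is a function of $\varphi^\perp$. The conditional mean of $Y$ is thus $p_1(y_0)/\Psi_1(y_0)\ge p_1(y_0)$. On $\Omega_N^+$,

$$|y_0|\le|\langle\varphi,\Delta^2\theta_Q\rangle|+\frac{\sum_Q\varphi}{\sum\theta_Q}\le Cr^{-2-d/2}\sum_Q\varphi.$$

By Markov's inequality, $|y_0|\le CM_Q$ with probability at least $\frac12$. Hence $E_N^+Y\ge\frac12p_1(CM_Q)$. □

We apply this along one face of the box. Write $j:=N+1-x_1$ and $x':=(x_2,\dots,x_d)$. For dyadic $r\in[r_0,N/16]$, let

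$$T_r:=\{x\in V_N:j\le2r,\ |x'|_\infty\le N/2\}.$$

Choose a family $\mathcal Q_r$ of at least $c(N/r)^{d-1}$ disjoint cubes of side $r$ in $T_r\cap\{j>r\}$. Cubes belonging to different $r$ are disjoint as well.

PROOF OF THEOREM 1.5(A). The lower bound is Lemma 4.1. For the upper bound we may assume that $N$ is large. By Jensen's inequality,

$$\|\Delta u\|^2\le\log E_N^+e^{\langle\Delta\varphi,\Delta u\rangle}\le\tfrac12\|\Delta u\|^2-\log P_N(\Omega_N^+).$$

It thus suffices to show $\|\Delta u\|^2\ge cN^{d-1}$, and we may suppose that $\|\Delta u\|^2\le N^{d-1}$. Lemma 2.1(a) and the Cauchy–Schwarz inequality then give $\sum_{T_{r_0}}u\le CN^{d-1}$. Hence $M_Q\le C$ for at least half of the cubes in $\mathcal Q_{r_0}$. The functions $\Delta\theta_Q$ are orthonormal, so the claim follows from Bessel's inequality and Lemma 6.1. □

PROOF OF THEOREM 1.5(B). Let $M:=N^{-d-1}\sum_xu_x$. For $r$ as above, and also for $r=\infty$, define $k_r:\mathbb Z\to[0,\infty)$ by $k_r(j)=0$ for $j\le0$ and

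$$k_r(j+1)-2k_r(j)+k_r(j-1)=\Big(1-\frac j{4r}\Big)_+^2,\qquad j\ge0.$$

Then $k_r(j)\le k_\infty(j)=j(j+1)/2$ for $j\ge0$. The centered fourth difference of $k_r$ is nonnegative for $j\ge1$, and equals $1/(8r^2)$ for $1\le j\le2r$. For $j\ge N/4$, the function $k_r$ is a polynomial of degree at most $2$.

Take smooth cutoffs $\chi_1$, $\chi_2$ with values in $[0,1]$. Let $\chi_1=1$ on $(-\infty,\frac12]$ and $\chi_1=0$ on $[1,\infty)$. Let $\chi_2=1$ on $[-\frac12,\frac12]^{d-1}$, with support in $[-\frac34,\frac34]^{d-1}$. The functions

$$f_r(x):=k_r(j)\chi_1(j/N)\chi_2(x'/N)$$

are supported in $V_N$. Every term of $\Delta^2f_r$ in which a difference falls on a cutoff is $O(N^{-2})$. Hence, on $V_N$,

$$|\Delta^2f_\infty|\le CN^{-2},\qquad\Delta^2f_r\ge\frac1{8r^2}1_{T_r}-CN^{-2}.$$

Since $\langle u,\Delta^2f_r\rangle=\langle\nu,f_r\rangle\le\langle\nu,f_\infty\rangle=\langle u,\Delta^2f_\infty\rangle$, we obtain

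$$\langle\nu,f_\infty\rangle\le CMN^{d-1},\qquad\sum_{T_r}u\le CMr^2N^{d-1}.\tag{21}$$

By the second bound, $M_Q\le CMr^{d/2-1}$ for at least half of the cubes $Q\in\mathcal Q_r$. On each of these cubes, $f_\infty\ge r^2/2\ge cr^{d/2}\theta_Q$. Lemma 6.1 and the first bound in (21) now give

$$M\ge c\sum_rr^{1-d/2}\exp(-CM^2r^{d-2}),$$

where the sum is over dyadic $r\in[r_0,N/16]$.

If $d\ge3$, the term $r=r_0$ shows that $M\ge c$. If $d=2$, we get $M\ge ce^{-CM^2}\log N$, so that $M\ge c\sqrt{\log\log N}$. In both cases $E_N^+\overline\varphi_N\ge ca_N$.

Finally, the Poincaré inequality gives $G_N\le CN^4I$. Hence $\operatorname{var}_N(\overline\varphi_N)\le CN^{4-d}=o(a_N^2)$, and (11) completes the proof. □

## APPENDIX A: HARDY INEQUALITIES FOR NONNEGATIVE FUNCTIONS

We begin with a lattice version of a pointwise interpolation inequality of Maz'ya and Shaposhnikova [17].

LEMMA A.1. *Let $s:\mathbb Z^d\to[0,\infty)$ have finite support. There is a function $m\ge|\Delta s|$ with $\|m\|\le C\|\Delta s\|$ and $\Gamma(s)\le sm+m^2$.*

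PROOF. Fix a lattice unit vector $e$. Let $s''(x):=s(x+e)-2s(x)+s(x-e)$ and

$$m_e(x):=\sup_{n\ge0}\frac1{2n+1}\sum_{|i|\le n}|s''(x+ie)|.$$

The Hardy–Littlewood maximal theorem on $\mathbb Z$ and Plancherel's theorem give $\|m_e\|\le C\|s''\|\le C\|\Delta s\|$. Put $q:=s(x+e)-s(x)$. For $n\ge1$, the discrete Taylor formula gives

$$0\le s(x\pm ne)\le s(x)\pm nq+2n^2m_e(x).$$

Thus $|q|\le s(x)/n+2nm_e(x)$. If $m_e(x)=0$, then $q=0$. Otherwise we take $n=1+\lfloor\sqrt{s(x)/m_e(x)}\rfloor$, and get

$$|q|\le3\sqrt{s(x)m_e(x)}+2m_e(x).$$

The lemma follows with $m:=C\sum_em_e$. □

PROOF OF LEMMA 2.1. (a) Since $s\ge0$, we have $s(y)\le2d\,s(x)+|\Delta s(x)|$ for $y\sim x$. If $\rho(x)\le R$, we iterate this along a path of length at most $dR$ from $S$ to $x$. This gives

$$s(x)\le C(R)\max_{|y-x|\le dR}|\Delta s(y)|.$$

Now square and sum over $x$.

(b) By (1) and Lemma A.1, $\Delta(s^2)\le4sm+2m^2$. Hence

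$$c_0\|Us\|^2\le\sum\psi s^2+\langle w,\Delta(s^2)\rangle\le\sum\psi s^2+4\|Us\|\|m\|+2\|m\|^2.$$

This gives the required bound on $\|Us\|^2$. Moreover, $\sum U\Gamma(s)\le\|Us\|\|m\|+\|m\|^2$.

(c) Let $\alpha:=2\beta-2$, $w:=\rho^{-\alpha}$ and $U:=\rho^{-\beta}$. Then $w\le U\le1$ and $\alpha>d-2$. If $a\in S$ is nearest to $x$, then $w\ge(1+|\cdot-a|)^{-\alpha}$, with equality at $x$. By Taylor's formula,

$$\Delta w(x)\ge\alpha(\alpha+2-d)\rho(x)^{-\alpha-2}-C\rho(x)^{-\alpha-3}.$$

Thus $\Delta w\ge cU^2-C1_{\{\rho\le R\}}$ for a constant $R$, and we conclude by (a) and (b). □

## APPENDIX B: EXISTENCE OF THE FREE ENERGY

Fix $\varepsilon\ge0$ and $\mu$. Constants may now depend on both. Since $Z_N^+=Z_N^{0,\mu}$, the following lemma shows that $F_\mu$ is well defined.

LEMMA B.1. *The sequence $|V_N|^{-1}\log Z_N^{\varepsilon,\mu}$ has a finite limit.*

PROOF. Let $f_N(\beta)$ denote this quantity with $H$ replaced by $\beta H$. It is bounded uniformly in $N$ and $\beta\in[\frac12,2]$. For the lower bound, restrict all heights to $(0,1)$. For the upper bound, rescale the field and use (16) and (19). Since $f_N$ is convex and nonincreasing, it is Lipschitz on $[1,2]$, uniformly in $N$.

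Fix $n$ and $\eta\in(0,1)$. For large $N$, place translates $Q$ of $V_n$ in $V_N$ at mutual distance at least $3$, in such a way that the uncovered set $R$ has at most $C|V_N|/n$ points. The functions $\Delta(\varphi1_Q)$ have disjoint supports. If the heights on $R$ lie in $(0,\eta)$, then

$$H(\varphi)\le(1+\eta)\sum_QH(\varphi1_Q)+(1+\eta^{-1})H(\varphi1_R)\le(1+\eta)\sum_QH(\varphi1_Q)+C|R|.$$

Integrating over such configurations, we get

$$\liminf_{N\to\infty}f_N(1)\ge f_n(1+\eta)-\frac{C(\eta)}n\ge f_n(1)-C\eta-\frac{C(\eta)}n.$$

Take the upper limit as $n\to\infty$, and then let $\eta\downarrow0$. □
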